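\documentclass{amsart}
\usepackage{geometry,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\nx}{\operatorname{next}}
\newcommand{\sig}{\operatorname{sig}}

\begin{document}
\title{The unitary dual of $SO^*(2n)$ and $Sp(p,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible unitary representations of the quaternionic classical groups $SO^*(2n)$ and $Sp(p,q)$, in every rank and at every infinitesimal character.
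\end{abstract}

\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}\label{sec-intro}
\subsection{The unitary dual}
The irreducible unitary representations of the general linear groups over $\mathbb R$, $\mathbb C$ and $\HH$ were determined by Vogan \cite{V86}, and those of the complex symplectic and orthogonal groups by Barbasch \cite{B89}. Wong and Zhang \cite{WZ1} completed the complex classical case by treating the spin groups, and went on to $U(n,2)$ in \cite{WZ2}. Here we solve the problem for the isometry groups of quaternionic forms, $SO^*(2n)$ and $Sp(p,q)$.

The unitarity of any one representation can be decided from Kazhdan--Lusztig--Vogan polynomials \cite{ALTV} or from its Hodge filtration \cite{DV}, but these criteria do not describe the unitary dual of a family of groups. For our two families, the earlier descriptions known to us cover particular parts of it. These include the group $Sp(n,1)$ \cite{BS}, regular integral infinitesimal character \cite{SR}, the special unipotent representations \cite{BT,BMSZ}, and, recently, all Arthur packets \cite{AIMV}. For singular integral infinitesimal character, Barbasch and Trapa \cite{BT} stated a conjecture whose open part is exhaustion.

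\subsection{Induction by complementary series}
To prove non-unitarity, Wong and Zhang induce a representation with Stein complementary series until its parameter becomes simple \cite[Section 6]{WZ1}. Arguments of this kind go back to Barbasch \cite{B89} and Tadi\'c \cite{T}, and Atobe and M\'inguez \cite{AM} use induction with Speh representations for $p$-adic groups. We push the method to its limit. After enough such inductions \emph{all} composition factors are unitary, and the list of them is the expansion of the original character as a Laurent polynomial in Speh representations. Unitarity can then be read off from the poles of this expansion.

Reading Laurent expansions as lists of composition factors is an idea from the monoidal categorification of cluster algebras \cite{HL,KKKO,KK}, although we use no theorem from that subject. The parity condition below is modelled on the interlacing conditions for generic complementary series in \cite{LMT,B10}.

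\subsection{Main results}
Characters of $GL(k,\HH)$, taken up to duality, form a polynomial ring $\PP$. Every element of $\PP$ has a Laurent expansion in twisted Speh representations $\delta_r(l,s)$ with $s$ in the closed Stein interval. In Definition \ref{def-tile} we build certain elements of $\PP$, called \emph{tiles}, by an elementary recursion. A tile is \emph{even} if, whenever $\delta_r(l,s_0)$ has exponent $-1$ in one of its terms, the exponents of the $\delta_r(l,s)$ with $s>s_0$ in that term have even sum. Finally, an explicit Pfaffian formula \eqref{eq-Phi} embeds the virtual characters of $SO^*(2n)$ in $\PP$ by a map $\Phi$.

\begin{theorem}[Theorems \ref{thm-main} and \ref{thm-sp}]\label{thm-intro}
Consider real infinitesimal characters.
\begin{enumerate}
\item[(a)] The irreducible unitary characters of $SO^*(2n)$ are exactly the virtual characters $\Theta$ for which $\Phi(\Theta)$ is an even tile.
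\item[(b)] An irreducible representation of $Sp(p,q)$ is unitary if and only if its theta lift to $SO^*(2n)$, for $n$ even and large, is one of the representations in (a).
\end{enumerate}
\end{theorem}

The remaining unitary representations are unitarily induced from these (Section \ref{sec-real}). The list in (a) involves no Kazhdan--Lusztig--Vogan polynomials, and it gives each unitary representation together with its expansion in standard modules. The lift in (b) is known explicitly on Langlands parameters \cite{LPTZ}. Our description is recursive: we do not identify the tiles with cohomologically induced modules, so we do not claim the conjecture of \cite{BT} in its stated form.

\subsection{Structure of the manuscript}
Section \ref{sec-prelim} collects known facts, and Section \ref{sec-main} states the classification. In Section \ref{sec-stable} we use the universal cover of $SO^*(2n)$ to reduce it to a question about a basis of $\PP$. Section \ref{sec-int} shows that the tiles are the basis elements with simple poles. Unitarity and non-unitarity are proved in Sections \ref{sec-unit} and \ref{sec-nonunit}, and $Sp(p,q)$ is treated in Section \ref{sec-sp}. Appendix \ref{sec-app} contains three determinantal identities.

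\section{Preliminaries}\label{sec-prelim}
Representations are Harish-Chandra modules of finite length, with real infinitesimal character unless stated otherwise. Normalized parabolic induction is written $\tau\times\tau'$ for general linear groups and $\tau\rtimes\pi$ for $SO^*(2n)$. The entries of an infinitesimal character are called its \emph{coordinates}.

\subsection{Representations of $GL(k,\HH)$}
For real $\lambda,\mu$ with $r=\lambda-\mu\in\Z_{>0}$, let
\[\gamma(\lambda,\mu)=\gamma_r(e),\qquad e=\tfrac12(\lambda+\mu),\]
be the $r$-dimensional representation of $\HH^\times$ with coordinates $(\lambda,\mu)$. We call it an \emph{arc} of \emph{exponent} $e$. Put $\gamma(\mu,\lambda)=-\gamma(\lambda,\mu)$ and $\gamma(\lambda,\lambda)=0$. By the Langlands classification, the sum $\mathcal G$ of the Grothendieck groups of the $GL(k,\HH)$ is the polynomial ring on the arcs. The Hermitian dual is written $\tau^\vee$, so $\gamma_r(e)^\vee=\gamma_r(-e)$.

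A \emph{block} is a pair $(r,l)$ of positive integers. Put $\kappa=1$ if $r=1$, and $\kappa=\frac12$ if $r\geq2$. Let $\delta_r(l,s)$ be the Langlands quotient of
\[\gamma_r(s+\kappa(l-1))\times\gamma_r(s+\kappa(l-3))\times\dots\times\gamma_r(s-\kappa(l-1)),\]
and let $\delta_r(0,s)=1$. This is a character for $r=1$ and a twisted Speh representation for $r\ge2$. We use the following facts from \cite{V86,BR}.
\begin{itemize}
\item[(G1)] The representation $\delta_r(l,0)$ is unitary. The product $\delta_r(l,s)\times\delta_r(l,-s)$ is unitary for $0\le s<\kappa$, and is not unitary for $s>\kappa$.
\item[(G2)] A product of irreducible unitary representations is irreducible.
\item[(G3)] The Pfaffian $\Pf(\gamma(\lambda,\mu))$ of a decreasing list of $2l$ numbers in a coset of $\Z$ is the class of a finite-dimensional representation. For consecutive numbers centred at $s$ it is $\delta_1(l,s)$. For $r\geq2$ we have $\delta_r(l,s)=\det(\gamma(\lambda,\mu))$, where $\lambda$ and $\mu$ run downwards through $l$ consecutive numbers centred at $s+\frac r2$ and $s-\frac r2$.
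\end{itemize}
For $r=1$ the determinant in (G3) is a product of two Pfaffians, and for $r=0$ it is a square or zero. So the Desnanot--Jacobi identity gives
\begin{equation}\label{eq-T}
\delta_r(l,s+\kappa)\,\delta_r(l,s-\kappa)=\delta_r(l+1,s)\,\delta_r(l-1,s)+H_r(l,s),
\end{equation}
where $H_r(l,s)=\delta_{r+1}(l,s)\delta_{r-1}(l,s)$ for $r\geq3$, and
\begin{gather*}
H_1(l,s)=\delta_2(2l,s),\qquad H_2(2k,s)=\delta_3(2k,s)\,\delta_1(k,s+\tfrac12)\,\delta_1(k,s-\tfrac12),\\
H_2(2k+1,s)=\delta_3(2k+1,s)\,\delta_1(k,s)\,\delta_1(k+1,s).
\end{gather*}

\subsection{Representations of $SO^*(2n)$}
Let $G_n=SO^*(2n)$, with maximal compact subgroup $K=U(n)$. Its maximal Levi subgroups are the $GL(k,\HH)\times G_{n-2k}$. Let $R$ be the sum of the Grothendieck groups of all $G_n$, and let $R_n(m)$ be the part for $G_n$ with coordinates in $[-m,m]$. Since $\tau\rtimes\pi$ and $\tau^\vee\rtimes\pi$ have the same class, $R$ is a module over
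\[\PP=\mathcal G/(\gamma-\gamma^\vee),\]
the polynomial ring on the arcs of exponent $e\ge0$. It is generated over $\PP$ by the limits of discrete series.

Cohomological induction from $U(1)\times G_n$ to $G_{n+1}$, through the two opposite parabolic subalgebras, gives $\PP$-linear operators $a_\lambda,b_\lambda$ on $R$ for $\lambda\in\Z$. We normalize them as follows. For $\lambda_1>\dots>\lambda_n>0$, a word such as $a_{\lambda_1}b_{\lambda_2}\cdots a_{\lambda_n}1$ is the discrete series with Harish-Chandra parameter $(\lambda_1,-\lambda_2,\dots,\lambda_n)$. Other values of the $\lambda_i$ are reached by coherent continuation. The Hecht--Schmid identities for compact and noncompact simple roots (see \cite{SV,KV}) read
\begin{equation}\label{eq-cliff}
a_\lambda a_\mu=-a_\mu a_\lambda,\qquad b_\lambda b_\mu=-b_\mu b_\lambda,\qquad a_\lambda b_\mu+b_\mu a_\lambda=\gamma(\lambda,-\mu),\qquad b_\lambda1=a_{-\lambda}1.
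\end{equation}
Hence $R$ is also generated over $\PP$ by the elements
\[v_I=a_{\lambda_1}\cdots a_{\lambda_j}1,\qquad I=\{\lambda_1>\dots>\lambda_j\}\subset\Z.\]
Each $v_I$ continues the holomorphic discrete series, and is the class of a generalized Verma module with $K$-spectrum $F\otimes S(\mathfrak p^+)$.

We shall use the following case of the irreducibility theorem of Speh and Vogan \cite{SV}.
\begin{itemize}
\item[(SV)] Let $\tau,\tau',\pi$ be irreducible, and let the coordinates of $\tau$ lie in $t+\Z$. If $\tau'$ has no coordinate in $t+\Z$, then $\tau\times\tau'$ is irreducible. If $2t\notin\Z$ and $\pi$ has no coordinate in $\pm t+\Z$, then $\tau\rtimes\pi$ is irreducible.
\end{itemize}

\subsection{Hermitian forms}
Since $G_n$ has a compact Cartan subgroup, every irreducible representation with real infinitesimal character is Hermitian. For a module $X$ with a nondegenerate invariant form, let $\sig X$ be the $K$-character of the positive part minus that of the negative part. We recall three facts from \cite{V84}.
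\begin{itemize}
\item We have $\sig X=\sum_S c_S\sig S$ over the composition factors $S$, where $|c_S|\le[X:S]$ and $c_S\equiv[X:S]\pmod 2$.
\item In a family of induced Hermitian modules the signature is constant along irreducible intervals. Next to a reducibility point it is a signed sum of the signatures of the Jantzen layers.
\item Every $\sig X$ is an integer combination of $K$-characters of tempered representations.
\end{itemize}

\subsection{Reduction to real parameters}\label{sec-real}
Every irreducible unitary representation of a real reductive group is irreducibly induced from a unitary representation of a Levi subgroup that has real infinitesimal character up to a unitary twist \cite[Theorem 16.10]{Kn}. The Levi subgroups of $SO^*(2n)$ and $Sp(p,q)$ are products of groups $GL(k,\HH)$ with one group of the same family. By \cite{V86}, it is therefore enough to treat real infinitesimal characters.

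\section{The main theorem}\label{sec-main}
\subsection{Laurent expansions}\label{sec-laurent}
Order the arcs of $\PP$ by exponent. Break ties first by the fractional part, in $[0,1)$, of their coordinates, and then by $r$. Each argument involves only finitely many cosets $\pm t+\Z$, among which we always include $\Z$ and $\frac12+\Z$, and the arcs in these cosets are well ordered. Let $\PP_{<y}$ be the subring generated by the arcs smaller than $y$.

A \emph{variable} is an element $x=\delta_r(l,s)$ of $\PP$ with $l\ge1$ and $0\le s\le\kappa$. It is an \emph{end} if $s=\kappa$. Put
\[x^\pm=\delta_r(l\pm1,\kappa-s),\qquad \tp(x)=\gamma_r(s+\kappa(l-1)),\qquad \nx(x)=\tp(x^+)=\gamma_r(\kappa(l+1)-s).\]
Thus $\nx(x)>\tp(x)$ unless $x$ is an end. For an end $z$ in the block $(r,l)$, equation \eqref{eq-T} becomes
\begin{equation}\label{eq-end}
z^2=z^+z^-+H_r(l,0).
\end{equation}
Both summands are classes of unitary representations, and no end occurs in them.

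To an arc $y$ of exponent $e$ we attach three elements $z,x,\zeta$, \emph{and we keep this notation throughout}. If $e>0$, let $z$ be the unique variable with $\tp(z)=y$ and $s>0$. If $e=0$, let $z=y$. Let $x=z^-$. Let $\zeta=z^+$ if $z$ is an end, and $\zeta=z$ otherwise. Expansion along the corner entry in (G3) gives
\begin{equation}\label{eq-W}
z=xy-W,
\end{equation}
where $x$ and $W$ involve only arcs of exponent less than $e$. The element $W$ is the class of a representation, since $z$ is a quotient of $y\times x^\vee$. Either $x=1$ and $W=0$, or $x$ is a variable, not an end, with $\nx(x)=y$.

Among the products $\zeta^i$ and $\zeta^iz$ there is exactly one, $z_j$, of degree $j$ in $y$ for each $j\ge0$. Its leading coefficient is a power of $x$. A \emph{monomial} is a finite product $\prod x^{n(x)}$ of variables in which $n(x)\in\{0,1\}$ for ends and $n(x)\in\Z$ otherwise.

\begin{lemma}\label{lem-laurent}
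The variables are pairwise non-associate primes of $\PP$. Every $f\in\PP$ is uniquely an integer combination of monomials. If a variable $x$ has negative exponent in the expansion of an arc $y$, then $\nx(x)$ equals $y$ or has smaller exponent than $y$.
\end{lemma}
\begin{proof}
Use induction on $y$. We have
\begin{equation}\label{eq-split}
\PP_{<y}[y]\subset\bigoplus_{j\ge0}z_j\,\PP_{<y}[x^{-1}].
\end{equation}
Together with \eqref{eq-end} and \eqref{eq-W}, this gives the last two assertions.

If $x\neq1$, Lemma \ref{lem-app} shows that $W$ divides, modulo $x$, a product of earlier variables different from $x$. So $x\nmid W$, and $z$ is prime by \eqref{eq-W}. If $z$ is an end, then
\begin{equation}\label{eq-quad}
z^+=xy^2-2Wy+(W^2-H_r(l,0))/x.
\end{equation}
This polynomial in $y$ is primitive, and its discriminant $4H_r(l,0)$ is not a square. So $z^+$ is prime.
\end{proof}

The monomials that occur in $f$ are its \emph{terms}. We say that $f$ has a \emph{pole of order $k>0$} at $x$ if the least exponent of $x$ in a term is $-k$. By Lemma \ref{lem-laurent}, $x$ divides $f$ whenever it has positive exponent in every term, and a monomial with a negative exponent is not in $\PP$.

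\subsection{Tiles}
\begin{definition}\label{def-tile}
The set of \textbf{tiles} is the smallest subset of $\PP$ that contains $1$ and has the following property. If $y$ is an arc, $T_0,T_1\in\PP_{<y}$ are tiles and $i\ge0$, then
\begin{enumerate}
\item[(a)] $\zeta^iT_0$ and $\zeta^izT_0$ are tiles;
\item[(b)] if $x$ divides $zT_0+T_1$ but not $T_0$, then $\zeta^i(zT_0+T_1)/x$ is a tile.
\end{enumerate}
A tile is \textbf{even} if each of its terms $\prod x^{n(x)}$ satisfies, for all $r,l,s_0$,
\begin{equation}\label{eq-even}
n(\delta_r(l,s_0))=-1\quad\Longrightarrow\quad \sum_{s>s_0}n(\delta_r(l,s))\in2\Z.
\end{equation}
\end{definition}

The recursion produces the tiles with given coordinates in finitely many steps. It shows that a tile is a sum of distinct monomials and has only simple poles.

\begin{example}
Let $r\ge2$ and $0<s<\frac12$. By \eqref{eq-T}, $x'=\delta_r(l,1-s)$ is a sum of two monomials, with a pole at $\delta_r(l,s)$. Theorem \ref{thm-tiles} and the arguments of Section \ref{sec-unit} give the following table.
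\begin{center}
\begin{tabular}{|c|c|c|}\hline
Element of $\PP$ & Tile? & Even? \\ \hline
a monomial without poles & yes & yes\\ \hline
$x'$ & yes & yes\\ \hline
$\delta_r(l,\alpha)\,x'$, $0\le\alpha<s$ & yes & yes\\ \hline
$\delta_r(l,\alpha)\,x'$, $s<\alpha\le\frac12$ & yes & no\\ \hline
$(x')^2$ & no & \\ \hline
\end{tabular}
\end{center}
\end{example}

\subsection{Statement of the main theorem}
Fix integers $n,m\ge0$ and $M\geq 2m+1$ with $M\equiv n\pmod2$. Let $\eta_1>\dots>\eta_M$ be the integers from $m+M$ down to $m+1$. Every $\Theta\in R_n(m)$ can be written as $\sum_If_Iv_I$ with $f_I\in\PP$ and $I\subset[-m,m]$. Define
\begin{equation}\label{eq-Phi}
\Phi(\Theta)=\sum_If_I\,\Pf\begin{pmatrix}\gamma(\eta_i,\eta_j)&\gamma(\eta_i,-\lambda_k)\\ \gamma(-\lambda_k,\eta_j)&0\end{pmatrix},\qquad I=\{\lambda_1>\lambda_2>\cdots\}.
\end{equation}
We show in Section \ref{sec-reduce} that $\Phi$ is well defined and injective.

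\begin{theorem}\label{thm-main}
An element $\Theta\in R_n(m)$ is the class of an irreducible unitary representation of $SO^*(2n)$ if and only if $\Phi(\Theta)$ is an even tile. For an irreducible $\pi$, the element $\Phi(\pi)$ is a tile if and only if it has no pole of order greater than one.
\end{theorem}

Each block contains exactly one variable with integer coordinates. Hence \eqref{eq-even} is automatic in that case, and we obtain:

\begin{corollary}
An irreducible representation $\pi$ of $SO^*(2n)$ with integer coordinates is unitary if and only if $\Phi(\pi)$ has only simple poles.
\end{corollary}

\section{Reduction to stable $K$-types}\label{sec-stable}
\subsection{A basis of $\PP$}
Let $u$ be a real number that is transcendental over the field generated by the coordinates in question; we call it \emph{generic}. Consider the representations of the universal cover of $G_{2k}$ whose $K$-types have the form $\tau\otimes\det^u$ with $\tau\in\widehat{U(2k)}$. For $k=0$ the cover is understood to be $\Z$, and $1$ denotes its character determined by $u$.

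No coordinate is congruent to $\pm u$ modulo $\Z$. So no limits of discrete series occur, the rank one intertwining operators for long roots are isomorphisms, and tempered principal series are irreducible. Hence the irreducible representations are the Langlands quotients $J(w,u)$ of
\[I(w,u)=y_1\times\dots\times y_k\rtimes1,\qquad w=y_1\cdots y_k,\quad y_1\ge\dots\ge y_k.\]
Their Grothendieck group is therefore $\PP$, and their classes $f_w$ form a basis $\BB$ of $\PP$. Proposition \ref{prop-stable} shows that $\BB$ does not depend on $u$. An element of $\PP$ is \emph{effective} if it is a nonnegative combination of $\BB$, and its \emph{constituents} are the basis elements that occur. Products of effective elements are effective. So are the images of representations of $GL(k,\HH)$.

\begin{lemma}\label{lem-order}\leavevmode
\begin{enumerate}
\item[(a)] The product $w$ is the lexicographically largest product of arcs in $f_w$. The groups $\PP_{<y}$ and $\PP_{<y}+y\PP_{<y}$ are spanned by subsets of $\BB$.
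\item[(b)] If $y$ has positive exponent and $L\in\BB\cap\PP_{<y}$, then $yL+\PP_{<y}$ contains a unique element $N(L)$ of $\BB$.
\end{enumerate}
\end{lemma}
\begin{proof}
Factor the long intertwining operator of $I(w,u)$ into rank one operators. Only factors coming from $GL(2,\HH)$ can have a kernel. The constituents of such a kernel have two arcs whose exponents lie strictly between those of the two inducing arcs. So the parameter of any other constituent of $I(w,u)$ is obtained by repeatedly replacing two arcs by two arcs whose exponents are smaller than the larger of the old ones. This proves (a).

For (b), the image of $y\rtimes L\to y^\vee\rtimes L$ is the Langlands quotient. Every rank one factor of this operator involves $y$. So its kernel has all constituents in $\PP_{<y}$.
\end{proof}

\subsection{Stable $K$-types}
Call a representation of $G_n$ \emph{negligible} if, for each $\tau\in\widehat K$, the $K$-type $\tau\otimes\det^{-j}$ does not occur in it for large $j$.

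\begin{proposition}\label{prop-stable}
There is a $\PP$-linear map $\varepsilon:R\to\PP$ with $\varepsilon(1)=1$ and $\varepsilon(v_I)=0$ for $I\ne\emptyset$. It kills the negligible irreducible representations, and maps the other irreducible representations bijectively onto $\BB$.
\end{proposition}
\begin{proof}
Label the $K$-type $\tau\otimes\det^u$ by $\tau$. Then $I(w,u)$ is a fixed space on which the Lie algebra acts by operators polynomial in $u$. For generic $u$ its unique maximal submodule is invariant under field automorphisms, and so is defined over $\mathbb C(u)$. Dividing by the polynomial vectors of this submodule extends $J(w,u)$ to a polynomial family of modules, defined for all $u$.

Traces of $U(\mathfrak g)^K$ on isotypic spaces are polynomial in $u$, and they determine the class of a module. So the expression of $J(w,u)$ in terms of the $I(w',u)$ holds for all $u$. In particular $\BB$ is independent of $u$. Moreover, for $j\in\Z$, the module $J(w,-j)$ is a representation of the linear group with class $f_w\cdot1\in R$, and in it the label $\tau$ stands for $\tau\otimes\det^{-j}$.

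For generic $u$, the modules $J(w,u)$ and $J(w,u-1)$ are isomorphic. So $\tau$ and $\tau\otimes\det^{-1}$ have the same multiplicity as labels. Fix an infinitesimal character. Take a finite set $S$ of labels that contains such a pair, of nonzero multiplicity, for each of the finitely many $w$. For generic $u$ the $J(w,u)$ are irreducible and inequivalent. So the Hecke algebra of $(\mathfrak g,K)$ surjects onto the product of the endomorphism rings of their $S$-multiplicity spaces. This is a rank condition on polynomial matrices, and it holds for all but finitely many $u$.

Thus for large $j$ a single composition factor of $f_w\cdot1$, of multiplicity one, contains all of its $K$-types in $S\otimes\det^{-j}$, and different $w$ give different factors. By the choice of $S$ this factor is the same for $j$ and $j+1$. It does not change when $S$ is enlarged. So $f_w\cdot1$ has exactly one non-negligible composition factor, and this factor determines $w$.

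Let $\mathcal N\subset R$ be the span of the negligible irreducible representations. We have shown that $\PP\to R/\mathcal N$ takes $\BB$ to distinct basis elements. For $I\neq\emptyset$, the degrees of the $K$-types of $v_I$ are bounded below. So $v_I$ is negligible, and so is every module induced from it. Hence $\PP\to R/\mathcal N$ is onto, and $\varepsilon$ is given by its inverse.
\end{proof}

Write $L_f$ for the irreducible representation with $\varepsilon(L_f)=f\in\BB$. Through $\varepsilon$, the statement (SV) applies to $\BB$ as well.

A Hermitian module is \emph{stably definite} if there is a sign such that, for each $\tau$, the form is definite of that sign on the $\tau\otimes\det^{-j}$-isotypic space for large $j$. We call $f\in\BB$ \emph{stably unitary} if $L_f$ is stably definite.

\begin{lemma}\label{lem-deform}\leavevmode
\begin{enumerate}
\item[(a)] Let $\sigma$ be an irreducible Hermitian representation of $GL(k,\HH)$ and $X$ a non-negligible Hermitian module. Then $\sigma\rtimes X$ is stably definite if and only if $\sigma$ is unitary and $X$ is stably definite. The composition factors of a stably definite module are stably definite.
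\item[(b)] Let $f\in\BB$. If $\delta_r(l,s)f$ is stably unitary for $s$ near $s_0$ on one side, then all constituents of $\delta_r(l,s_0)f$ are stably unitary. If $\delta_r(l,s)f\in\BB$ for all $s$ in an interval, then it is stably unitary for all of these $s$ or for none.
\end{enumerate}
\end{lemma}
\begin{proof}
The character $\det$ of $U(2k+n)$ restricts to $1\otimes\det$ on $Sp(k)\times U(n)$. So the first assertion of (a) follows from Frobenius reciprocity. The second follows from the formula for $\sig X$.

For (b), the module $\delta_r(l,s)\rtimes L_f$ is irreducible for $s\neq s_0$ near $s_0$, by (SV). Apply the Jantzen filtration at $s_0$. If $\delta_r(l,s_0)f\in\BB$, only one composition factor is non-negligible. So on the $K$-types in question the signature changes at most by an overall sign.
\end{proof}

\subsection{The reduction}\label{sec-reduce}
Let $\RR=b_{\eta_1}\cdots b_{\eta_M}$. This is cohomological induction from $U(M)\times G_n$, and it is in the good range on $R_n(m)$. There it is exact and preserves irreducibility and unitarity \cite{KV}.

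By \eqref{eq-cliff} and Wick's formula, $\varepsilon(\RR v_I)$ is the Pfaffian in \eqref{eq-Phi}. So $\Phi=\varepsilon\circ\RR$ is well defined. The Pfaffians are nonzero because $M\geq|I|$. They have different multidegrees in the arcs $\gamma(\eta_i,-\lambda)$, and these arcs do not occur in the $f_I$. So $\Phi$ is injective. By Proposition \ref{prop-stable}, it takes distinct irreducible representations to distinct elements of $\BB$.

\begin{theorem}\label{thm-reduce}
An irreducible $\pi\in R_n(m)$ is unitary if and only if $\Phi(\pi)$ is stably unitary.
\end{theorem}
\begin{proof}
If $\pi$ is unitary, so is $\RR\pi$. Conversely, suppose that $\RR\pi$ is stably definite.

\smallskip\noindent\textbf{Step 1.} Consider the variables that are not ends and have coordinates in $[-m,m]$, lying in $\frac12\Z$ or congruent to a coordinate of $\pi$ up to sign. Let $\sigma$ be a high power of the product of the representations $x\times x^\vee$ over these variables. It is irreducible and unitary by (G1) and (G2). We claim that every composition factor of $\sigma\rtimes\pi$ is unitary.

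By Lemma \ref{lem-laurent}, $\sigma\pi$ is an integer combination of classes $\mathfrak m\,T$. Here $T$ is a limit of discrete series, and $\mathfrak m$ is a monomial in which the above variables have large exponents. Group the factors of $\mathfrak m$ with $s>0$ into pairs $\delta_r(l,s)\delta_r(l,s')$, with $s,s'$ both in $[0,\frac12]$ or both in $[\frac12,1]$. To do this, pair equal factors first, and then use the factors $\delta_1(l,\frac12)$ and $\delta_r(l,0)$ as partners for those left over. The unpaired factors have $s=0$. Together with $T$ they give a sum of irreducible unitary representations $Y$ with coordinates in $\frac12\Z$.

Now let all the $s,s'$ vary in the corresponding open intervals. The representation induced from the pairs and $Y$ is irreducible, by (G2) and (SV). It is unitary when $s=s'$ in each pair. So it is unitary throughout, and all composition factors are unitary on the boundary. This proves the claim.

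\smallskip\noindent\textbf{Step 2.} In the good range, the signature of a cohomologically induced module is computed from that of the inducing module by the same Blattner-type operator that computes its $K$-character (\cite{V84}; see \cite[Theorem 6.34 and Chapter IX]{KV}). The analogous statement for $\sigma\rtimes{}$ is Frobenius reciprocity. These two operators commute on $K$-characters of virtual representations, because $\RR$ is $\PP$-linear. Since $\sig\pi$ is such a $K$-character,
\[\sig\RR(\sigma\rtimes\pi)=\sig(\sigma\rtimes\RR\pi).\]
So $\RR(\sigma\rtimes\pi)$ is stably definite.

Write $\sig(\sigma\rtimes\pi)=\sum c_S\,S|_K$ over the unitary composition factors $S$. Each $\RR S$ is unitary, and is not negligible because $\Phi(S)\ne0$. Hence $c_S=\pm[\sigma\rtimes\pi:S]$ with a sign independent of $S$. Thus the form on $\sigma\rtimes\pi$ is definite, and so is the form on $\pi$.
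\end{proof}

\section{Intertwining operators and irreducibility}\label{sec-int}
In this section $\rtimes$ refers to the universal cover with generic $u$.

\subsection{Two irreducibility lemmas}
\begin{lemma}\label{lem-GL}
The representation $\delta_r(l,s)\times\gamma_{r'}(e)$ is irreducible if $|e-s|<\kappa(l+1)$. It is also irreducible if $|e-s|=\kappa(l+1)$ and $r'\neq r$.
\end{lemma}
\begin{proof}
By (SV) we may assume that both factors have coordinates in one coset of $\Z$. Twist them so that $s$ is small and nonzero, with sign opposite to that of $e-s$. Call the factors $\delta$ and $\gamma$. The subring of $\mathcal G$ for the new coset embeds in $\PP$, and $\gamma$ has no pole at $\delta$ by Lemma \ref{lem-laurent}.

In this subring, monomials without poles are classes of irreducible representations, since their products with their duals are irreducible by (G1) and (G2). Clearing denominators, we see that every representation has a Laurent expansion with nonnegative coefficients. So every term of a composition factor $S$ of $\delta\times\gamma$ is a term of $\delta\gamma$, and therefore $\delta$ divides $S$. The quotient has the two coordinates of $\gamma$, so it is a multiple of $\gamma$. Hence $S=\delta\gamma$.
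\end{proof}

\begin{lemma}\label{lem-selfdual}
For every variable $x=\delta_r(l,s)$ we have $x\rtimes1\cong x^\vee\rtimes1$.
\end{lemma}
\begin{proof}
This is clear for $s=0$. It also holds whenever $x\rtimes1$ is irreducible. That is the case for $2s\notin\Z$, by (SV). It is the case for $r=1$ too, since the degenerate principal series on the Shilov boundary of a tube domain is irreducible for generic $u$ \cite{Sa}.

There remains $E_r=\delta_r(l,\frac12)$ with $r\ge2$. For large $r$, the class of $E_r\rtimes1$ is cohomologically induced in the good range from such a degenerate principal series of a cover of $U(l,l)$. So $E_r\rtimes 1$ is irreducible.

We descend from $r+2$ to $r$. Tensor $E_{r+2}\rtimes1$ with the finite-dimensional representation of extremal weight $(-1^l,1^l)$, and project to the infinitesimal character of $E_r\rtimes1$. The class of the result is a sum of determinants as in (G3), in which each index has moved by at most $1$. In a nonzero determinant the row indices are distinct, with mean at least $\frac{r+1}2$, and the column indices are distinct, with mean at most $-\frac{r-1}2$. So the sum of the squares of the indices is at least its value for $E_r$, with equality only for the extremal weight.

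Hence the result has the same class as $E_r\rtimes1$. It has $E_r\rtimes1$ as a subquotient, by the same computation in $GL(l,\HH)$, and so it is $E_r\rtimes1$. Translation commutes with Hermitian duality, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop-base}
If $x$ is a variable and $L\in\BB\cap\PP_{<\nx(x)}$, then $xL\in\BB$.
\end{proposition}
\begin{proof}
Use induction on the index $l$ of $x$. By Lemma \ref{lem-GL}, $x\times y$ and $x^\vee\times y$ are irreducible for every arc $y<\nx(x)$.

Write $L$ as a quotient of $y_1\times\dots\times y_k\rtimes L_0$, where $y_1\geq\dots\geq y_k\ge\tp(x)$ and $L_0\in\BB\cap\PP_{<\tp(x)}$. Move $x$ past the $y_i$. Then $x\rtimes L$ is a quotient of
\[y_1\times\dots\times y_k\times\tp(x)\rtimes\big((x^-)^\vee\rtimes L_0\big).\]
The module in brackets is irreducible by induction, and its arcs are at most $\tp(x)$. So $x\rtimes L$ is a quotient of a standard module. It has a unique irreducible quotient, of multiplicity one, and is therefore irreducible as soon as it is isomorphic to its Hermitian dual $x^\vee\rtimes L$. For $L=1$ this is Lemma \ref{lem-selfdual}.

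In general $L$ is a subquotient of a principal series $I$ whose arcs are less than $\nx(x)$. Twist $x$ by a small parameter. The standard operator $x\rtimes I\to x^\vee\rtimes I$ factors into operators on the modules $x\times y$, $x\rtimes1$ and $y\times x^\vee$, all of which are irreducible at the point considered. After multiplication by a power of the parameter, it is therefore holomorphic and invertible there. It is functorial in $I$, so it induces an isomorphism $x\rtimes L\cong x^\vee\rtimes L$.
\end{proof}

\begin{corollary}\label{cor-pos}
If $L\in\BB\cap\PP_{<y}$, then $z_jL\in\BB$ for all $j$. Monomials without poles lie in $\BB$, and effective elements have Laurent expansions with nonnegative coefficients.
\end{corollary}
\begin{proof}
We have $\nx(z)\geq y$ and $\nx(\zeta)>y$, which gives the first assertion. The second follows by induction, and the third by clearing denominators.
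\end{proof}

\subsection{Irreducibility of tiles}
Fix an arc $y$ with $x\ne1$, and put $\mathcal S=\PP_{<y}$. By Proposition \ref{prop-base}, the ideal $x\mathcal S$ is spanned by basis elements. So $\mathcal S/x\mathcal S$ is a domain with basis $\BB_x=\{L\in\BB\cap\mathcal S: x\nmid L\}$ and nonnegative structure constants.

\begin{proposition}\label{prop-crux}
For $L\in\BB_x$ there is a unique $L^\flat\in\BB_x$ with $WL\equiv L^\flat\pmod x$. Moreover,
\[xN(L)=zL+L^\flat.\]
\end{proposition}
\begin{proof}
Take $W'$, $Z$ and the effective element $Q=(Z+zW')/x$ from Lemma \ref{lem-app}. By \eqref{eq-W} we have $WW'\equiv Z\pmod x$. By Proposition \ref{prop-base}, multiplication by $Z$ preserves $\BB\cap\mathcal S[y]$, so $WW'L\equiv ZL$ is a single element of $\BB_x$. Since $W$ and $W'$ are effective and $\mathcal S/x\mathcal S$ is a domain, $WL$ and $W'L$ are congruent to single elements $L^\flat$ and $L^\sharp$ of $\BB_x$. Also $(L^\sharp)^\flat=(L^\flat)^\sharp=ZL$.

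Put $C(L)=(zL+L^\flat)/x$, an element of $yL+\mathcal S$. Then
\[xN(L)=zL+L^\flat+x\big(N(L)-C(L)\big)\]
is effective. The basis elements $zL$ and $L^\flat$ are not in $x\mathcal S$. Hence $N(L)-C(L)$ is effective.

Write $W'L=L^\sharp+xD$ with $D\in\mathcal S$ effective. Then
\[QL=C(L^\sharp)+zD\]
is effective, and the coefficient of $y$ in it is $L^\sharp+xD$. Since $N(xL')=zL'$ for all $L'\in\BB\cap\mathcal S$, its constituents of degree one in $y$ add up to $N(L^\sharp)+zD$. So $C(L^\sharp)-N(L^\sharp)$ is also effective, and $N(L^\sharp)=C(L^\sharp)$.

Applying this to $L^\flat$ gives $N(ZL)=C(ZL)$. Since $N(ZL)=ZN(L)$ and $C(ZL)=ZC(L)$, we conclude that $N(L)=C(L)$.
\end{proof}

\begin{theorem}\label{thm-tiles}
The tiles are exactly the elements of $\BB$ that have no pole of order greater than one.
\end{theorem}
\begin{proof}
We use induction on the largest arc $y$. Tiles of type (a) lie in $\BB$ by Corollary \ref{cor-pos}. In type (b) we have $T_1\equiv WT_0\pmod x$, so $T_1=T_0^\flat$. The tile is then $\zeta^iN(T_0)$, which lies in $\BB$ by Proposition \ref{prop-base}.

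Conversely, let $f\in\BB$ have only simple poles, and degree $d>0$ in its largest arc $y$. Then $xf$ has no pole at $x$. By \eqref{eq-split} and Lemma \ref{lem-laurent}, $xf=\sum_{j\le d}z_jg_j$ with $g_j\in\PP_{<y}$. Let $L$ be the lexicographically largest constituent of $g_d$.

If $x\mid L$, then $f$ and $z_d(L/x)$ are basis elements with the same leading product of arcs. So they are equal, and $L/x$ has only simple poles.

Suppose that $x\nmid L$. We claim that $z_d=\zeta^iz$ for some $i$. Otherwise $z$ is an end and $z_d=\zeta^i$ with $d=2i$. By \eqref{eq-W} and \eqref{eq-quad}, the coefficient of $y^i$ in $xf$ is then $(-2W)^ig_d$ modulo $x$. This forces $x\mid g_d$, and hence $x\mid L$, a contradiction. Comparing leading products again,
\[f=\zeta^iN(L)=\zeta^i(zL+L^\flat)/x.\]
The terms of $zL$ and $L^\flat$ are distinct, so $L$ and $L^\flat$ have only simple poles. In both cases $f$ is a tile by induction.
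\end{proof}

\subsection{Binomials}
A \emph{binomial at $x$} is a tile whose only pole is at $x$. Let $y=\nx(x)$. By Definition \ref{def-tile}, a binomial at $x$ has the form
\begin{equation}\label{eq-binom}
\mathfrak h\,N(\mathfrak m_0)=\mathfrak h\,(z\mathfrak m_0+\mathfrak m_1)/x.
\end{equation}
Here $\mathfrak m_0,\mathfrak m_1\in\PP_{<y}$ are monomials, and $\mathfrak h$ is a monomial in $\zeta$ and in variables whose top arc exceeds $y$. So a binomial has two terms, and the exponents of $z$ in them differ.

We shall often use the following consequence of Corollary \ref{cor-pos}. An effective sum of two or three monomials, each of which has a pole, lies in $\BB$; for otherwise one of the monomials would lie in $\PP$.

For a tile $T$ and a pole $x$ of $T$, let $\sigma_x$ be the product of the squares of the other poles. The constituents of $\sigma_xT$ are monomials and binomials at $x$. We call the latter the \emph{binomials of $T$}. Each of them joins two terms of $T$.

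\begin{lemma}\label{lem-conn}
The terms of a tile form a connected graph under these joins.
\end{lemma}
\begin{proof}
Follow Definition \ref{def-tile}. Joins in $T_0$ and $T_1$ persist in the new tile, by the remark above. In case (b) there is a binomial at $x$. Its two terms have different exponents of $z$, so one comes from $T_0$ and the other from $T_1$.
\end{proof}

\section{Proof of unitarity}\label{sec-unit}
For $f,g\in\BB$, write $f\sim g$ if both or neither are stably unitary. The square of a variable that is not an end is the class of the unitary representation $x\times x^\vee$.

\begin{lemma}\label{lem-local}
Monomials without poles are stably unitary. A tile is stably unitary if and only if all of its binomials are.
\end{lemma}
\begin{proof}
In a monomial, deform the parameter $s$ of one factor to $0$. The product remains a monomial, so Lemma \ref{lem-deform} allows us to remove that factor. By induction we reach $1$.

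If a tile $T$ is stably unitary, then so are its binomials, by Lemma \ref{lem-deform}(a). Conversely, let $\sigma$ be the product of the squares of all poles of $T$. The non-negligible composition factors of $\sigma\rtimes L_T$ correspond to the terms of $T$. Each has multiplicity one and is stably definite, so the induced form assigns a sign to each term.

Write $\sigma\rtimes L_T=(x\times x^\vee)\rtimes(\sigma_x\rtimes L_T)$. A binomial at $x$ occurs once in $\sigma_xT$. If it is stably unitary, its two terms get the same sign. By Lemma \ref{lem-conn} all signs then agree. So $\sigma\rtimes L_T$ is stably definite, and hence so is $L_T$.
\end{proof}

For the rest of this section fix $x=\delta_r(l,s_0)$ with $s_0<\kappa$, and write $\delta(s)=\delta_r(l,s)$. The \emph{parity} of a monomial is the sum in \eqref{eq-even}, taken modulo $2$. Let $B$ be a binomial at $x$. Its product with a variable that is neither $x$ nor an end is again a binomial at $x$. So Lemma \ref{lem-deform} gives
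\begin{equation}\label{eq-alpha}
\delta(\alpha)B\sim\delta(\alpha')B,\qquad \delta(\alpha)\delta(\alpha')B\sim B\qquad(s_0<\alpha,\alpha'<\kappa).
\end{equation}
Write $B^*=\delta(\alpha)B$, with $\alpha$ in this interval and in general position.

\begin{proposition}\label{prop-parity}
The two terms of a binomial $B$ at $x$ have the same parity. If it is even, then $B$ is stably unitary and $B^*$ is not. If it is odd, then $B^*$ is stably unitary and $B$ is not.
\end{proposition}

We first prove this for one binomial at each $x$.

\subsection{Base cases}
Let $T=\delta(2\kappa-s_0)$. By \eqref{eq-T},
\[T=\big(x^+x^-+H_r(l,\kappa-s_0)\big)/x.\]
If $r\geq2$ or $s_0\ge\frac12$ (Case I), this is a binomial. If $r=1$ and $s_0<\frac12$ (Case II), put $a=\delta_2(2l,s_0)$. Applying \eqref{eq-T} once more,
\[T=\frac{x^+x^-}{x}+\frac{a^+a^-}{ax}+\frac{\delta_3(2l,\frac12-s_0)\,\delta(1-s_0)}{a}.\]
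In both cases $T$ is an even tile. In particular $\delta(s)\in\BB$ for all $0\le s\le2\kappa$. Deforming $s$ to $0$ shows that $T$ is stably unitary.

Next we show that $\delta(\alpha)T$ is not stably unitary. Take $\alpha$ in general position with $\max(s_0,\frac9{10}\kappa)<\alpha<\kappa$, and then $s_1$ in general position with $2\kappa-\alpha<s_1<\frac{11}{10}\kappa$. For $2\kappa-\alpha<s\le2\kappa$, the product $\delta(\alpha)\delta(s)$ is a sum of two or three monomials with poles, so it lies in $\BB$. Hence $\delta(\alpha)T\sim\delta(\alpha)\delta(s_1)$.

Now increase $\alpha$ to $s_1$. The product stays in $\BB$ by (SV), using (G2) at the endpoint. At the endpoint it is induced from $\delta(s_1)\times\delta(-s_1)$, which is irreducible and Hermitian but not unitary. By Lemma \ref{lem-deform}, $\delta(\alpha)T$ is not stably unitary.

In Case I this proves Proposition \ref{prop-parity} for $B=T$. The argument of Section \ref{sec-general} then proves it for all binomials at such $x$, and in particular for all binomials at $a$.

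In Case II, let $B$ be the binomial of $T$ at $x$. It has even parity, and is stably unitary because $T$ is. The tile $\delta(\alpha)T$ has two binomials. The one at $a$ has even parity, so it is stably unitary. By Lemma \ref{lem-local} the other one, $B^*$, is not. This proves the proposition for $B$.

\subsection{General case}\label{sec-general}
Let $B$ be a binomial at $x$, let $t\ne x$ be a variable, and let $B_1$ be a constituent of $tB$ that has a pole. We show that the proposition holds for $B$ if and only if it holds for $B_1$. Call $t$ \emph{counted} if $t=\delta(s)$ with $s>s_0$. We claim that
\begin{equation}\label{eq-step}
B_1\sim B^*\ \text{ if $t$ is counted},\qquad B_1\sim B\ \text{ otherwise}.
\end{equation}

Suppose that $t$ is not an end, so that $B_1=tB$. If $t$ is counted, use \eqref{eq-alpha}. Otherwise deform its parameter to $0$; the path avoids $x$.

Suppose that $t$ is an end. If the right side of \eqref{eq-step} is stably unitary, then so is $B_1$, by the previous case and passage to the limit. For the converse, note that at most one of the two summands of $t^2$ in \eqref{eq-end} involves $x$. So $tB_1$ has a pole at $x$. Hence it has a constituent $VB$, where $V$ is a summand of $t^2$ not involving $x$, and $VB\sim B$ since $V$ is unitary. Let $B_1$ be stably unitary. If $t$ is not counted, then $VB$ is stably unitary, by the implication already proved. If $t$ is counted, let $\alpha'\to\kappa$ in $\delta(\alpha)\delta(\alpha')B_1$; this shows that $VB^*$ is stably unitary. This proves \eqref{eq-step}.

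We may apply \eqref{eq-step} to $B^*$ and $B_1^*$ as well. Moreover, multiplication by $t$ changes the parity of each term exactly when $t$ is counted, because the summands in \eqref{eq-end} have even parity. The terms of $B_1$ occur in $tB$; conversely, either $B_1=tB$ or the terms of $VB$ occur in $tB_1$. With \eqref{eq-alpha}, this shows that the proposition holds for $B$ if and only if it holds for $B_1$.

It remains to connect any two binomials at $x$ by such steps and their inverses. First remove the factor $\mathfrak h$ in \eqref{eq-binom}, leaving $N(\mathfrak m_0)$ and $N(\mathfrak n_0)$. If $t\in\PP_{<y}$ and $L$ is a constituent of $t\mathfrak m_0$, then $N(L)$ is a constituent of $tN(\mathfrak m_0)$; compare the coefficients of $y$. So both binomials are connected to $N(L)$, where $L$ is a term of $\mathfrak m_0\mathfrak n_0$ not involving $x$. This proves Proposition \ref{prop-parity}. \qed

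\begin{corollary}\label{cor-even}
A tile is stably unitary if and only if it is even.
\end{corollary}
\begin{proof}
Combine Lemma \ref{lem-local} and Proposition \ref{prop-parity}. Multiplication by $\sigma_x$ does not change parities.
\end{proof}

\section{Proof of non-unitarity}\label{sec-nonunit}
Tiles that are not even have been dealt with in Corollary \ref{cor-even}. It remains to exclude higher poles.

\begin{proposition}\label{prop-double}
An element of $\BB$ with a pole of order $k\geq2$ is not stably unitary.
\end{proposition}
\begin{proof}
Suppose that $f$ is stably unitary, with a pole of order $k\ge2$ at $x=\delta(s_0)$. Multiply by high even powers of the other poles and pass to a constituent. By Corollary \ref{cor-pos}, we may thus assume that $x$ is the only pole of $f$. Let $f_1$ be a constituent of $xf$ with a pole of order $k-1$.

Let $s,s'>0$ be close to $s_0$ and on the same side of it. Then $\delta(s)\delta(s')f\in\BB$ by (SV) and (G2). This element is stably unitary for $s=s'$, and hence for all such $s,s'$. Letting $s\to s_0$, we find that $\delta(s')f_1$ is stably unitary. It has a pole of order $k-1$, so by induction we may assume that $k=2$.

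Then $f_1$ is a binomial at $x$, by Theorem \ref{thm-tiles}. Taking $s'>s_0$ shows that $f_1^*$ is stably unitary. If $s_0>0$, taking $s'<s_0$ shows that $f_1$ is stably unitary too. If $s_0=0$, the same conclusion holds because $x$ is unitary. This contradicts Proposition \ref{prop-parity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Theorem \ref{thm-tiles}, Corollary \ref{cor-even} and Proposition \ref{prop-double}, the stably unitary elements of $\BB$ are exactly the even tiles. The map $\Phi$ takes distinct irreducible representations to distinct elements of $\BB$. So if $\Phi(\Theta)$ is a tile, then $\Theta$ is the class of an irreducible representation. Now apply Theorem \ref{thm-reduce}. The last assertion of the theorem follows from Theorem \ref{thm-tiles}.
\end{proof}

\section{The unitary dual of $Sp(p,q)$}\label{sec-sp}
Let $\pi$ be an irreducible representation of $Sp(p,q)$ with coordinates in $[-m,m]$. Choose an even integer $n$ with $n>2(p+q)$ and $n>p+q+m$. The dual pair $(Sp(p,q),SO^*(2n))$ is then in the stable range. The theta lift $\theta(\pi)$ \cite{H} is nonzero, and its Langlands parameter is computed in \cite{LPTZ}. Its coordinates are those of $\pi$ together with $n-p-q-1,\dots,1,0$.

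\begin{theorem}\label{thm-sp}
The representation $\pi$ is unitary if and only if $\theta(\pi)$ is unitary, that is, if and only if $\Phi(\theta(\pi))$ is an even tile.
\end{theorem}
\begin{proof}
Stable range lifting preserves unitarity \cite{Li1}. Conversely, suppose that $\theta(\pi)$ is unitary. Consider the abelian unipotent radical of the Siegel parabolic subgroup of $G_n$. It acts on the oscillator representation through the Gram matrices of $n/2$ vectors in $\HH^{p,q}$. The smooth vectors of $\theta(\pi)$ form a quotient of those of the oscillator representation. So the spectrum of the radical on $\theta(\pi)$ consists of Hermitian matrices with at most $p$ positive and at most $q$ negative eigenvalues.

Since $p+q<n/2$, Li's classification of unitary representations of low rank \cite{Li2} applies. It shows that $\theta(\pi)$ is the lift of an irreducible unitary representation $\pi'$ of some $Sp(p',q')$ with $p'\le p$ and $q'\le q$. If $p'+q'<p+q$, then $n-p-q$ would be a coordinate of $\theta(\pi)$, contrary to the choice of $n$. So $(p',q')=(p,q)$, and $\pi\cong\pi'$ by Howe duality \cite{H}.
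\end{proof}

\appendix
\section{Three identities}\label{sec-app}
The following lemma was used in Lemma \ref{lem-laurent} and Proposition \ref{prop-crux}. Its proof depends only on Section \ref{sec-prelim}.

\begin{lemma}\label{lem-app}
Let $x=\delta_r(l,s)$ be a variable that is not an end, and let $y=\nx(x)$ and $z=x^+$. There are $W',Z\in\PP_{<y}$ with the following properties.
\begin{enumerate}
\item[(a)] The element $Z$ is a product of variables $t$, none of them an end, with $\nx(t)>y$.
\item[(b)] Both $W'$ and $(Z+zW')/x$ are images in $\PP$ of representations of general linear groups.
\end{enumerate}
\end{lemma}
\begin{proof}
The arc $y$ has exponent $\kappa(l+1)-s$. If the coordinates of $x$ lie in $\pm\frac14+\Z$, replace $\frac14$ by a slightly smaller number. By the tie-breaking rule, this changes neither the order of these arcs nor the identities among them. So we may assume that $s\neq\frac14,\frac34$.

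\smallskip\noindent\emph{(i) $s<\frac14$.} Put $y'=\gamma_r(s+\kappa(l+1))$, and take
\[W'=xy'-\delta_r(l+1,s+\kappa),\qquad Z=H_r(l+1,s).\]
By \eqref{eq-T}, $(Z+zW')/x=zy'-\delta_r(l+2,s)$. Each of these two differences is the kernel of the map onto a Langlands quotient. The arcs in $W'$ and $Z$ have exponent at most $\kappa(l+1)+s-\frac12$. The next arcs of the factors of $Z$ have exponent at least $\kappa(l+1)-s+\frac12$.

\smallskip\noindent\emph{(ii) $s'=\kappa-s<\frac14$.} Take $W'=x^-$ and $Z=H_r(l,s')$. By \eqref{eq-T}, $(Z+zW')/x=\delta_r(l,\kappa+s')$. Now $y$ has exponent $\kappa l+s'$. The arcs in $W'$ and $Z$ have exponent at most $\kappa l+s'-\frac12$. The next arcs of the factors of $Z$ have exponent at least $\kappa l+\frac12-s'$.

\smallskip\noindent\emph{(iii) $r=1$ and $\frac14<s<\frac34$.} Write $x=\Pf(\lambda,C)$, where $\lambda$ is the largest index and $C$ is the list of the other $2l-1$ indices. Let $\mu_1>\mu_2$ be the next two numbers below $C$, so that $z=\Pf(\lambda,C,\mu_1,\mu_2)$. Take
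\[W'=\Pf(\lambda+1,C),\qquad Z=\delta_2(2l+1,s-\tfrac12).\]
Thus $Z$ is the minor with rows $(\lambda+1,\lambda,C)$ and columns $(C,\mu_1,\mu_2)$. We have the identity of overlapping Pfaffians (cf.\ \cite{Knu})
\[Z=\Pf(\lambda,C)\Pf(\lambda+1,C,\mu_1,\mu_2)-\Pf(\lambda+1,C)\Pf(\lambda,C,\mu_1,\mu_2).\]
For $|C|=1$ this is checked by expanding both sides. The general case follows by taking the Schur complement of $2l-2$ consecutive indices of $C$. So $(Z+zW')/x=\Pf(\lambda+1,C,\mu_1,\mu_2)$, and (b) follows from (G3).

The arcs in $W'$ and $Z$ have exponent at most $l+|s-\frac12|$, and $\nx(Z)$ has exponent $l+1-|s-\frac12|$. The exponent $l+1-s$ of $y$ lies strictly between these two numbers.
\end{proof}

\begin{thebibliography}{KKKO}
\bibitem[AIMV]{AIMV} J. Adams, A. Ionov, L. Mason-Brown, D. Vogan, \emph{The unitarity of Arthur packets for real reductive groups}, arXiv:2606.01609.
\bibitem[ALTV]{ALTV} J. Adams, M. van Leeuwen, P. Trapa, D. Vogan, \emph{Unitary representations of real reductive groups}, Ast\'erisque 417 (2020).
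\bibitem[AM]{AM} H. Atobe, A. M\'inguez, \emph{Unitary dual of $p$-adic split $SO_{2n+1}$ and $Sp_{2n}$: the good parity case (and slightly beyond)}, preprint (2025).
\bibitem[BR]{BR} A. I. Badulescu, D. Renard, \emph{Unitary dual of $GL(n)$ at archimedean places and global Jacquet--Langlands correspondence}, Compos. Math. 146 (2010).
\bibitem[BS]{BS} M. W. Baldoni Silva, \emph{The unitary dual of $Sp(n,1)$, $n\ge2$}, Duke Math. J. 48 (1981).
\bibitem[B89]{B89} D. Barbasch, \emph{The unitary dual for complex classical Lie groups}, Invent. Math. 96 (1989).
\bibitem[B10]{B10} D. Barbasch, \emph{The unitary spherical spectrum for split classical groups}, J. Inst. Math. Jussieu 9 (2010).
\bibitem[BMSZ]{BMSZ} D. Barbasch, J.-J. Ma, B. Sun, C.-B. Zhu, \emph{Special unipotent representations of real classical groups: construction and unitarity}, arXiv:1712.05552.
\bibitem[BT]{BT} D. Barbasch, P. Trapa, \emph{Unitarity of unipotent representations of $Sp(p,q)$ and $SO^*(2n)$}, arXiv:1806.07770.
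\bibitem[DV]{DV} D. Davis, K. Vilonen, \emph{Unitary representations of real groups and localization theory for Hodge modules}, arXiv:2309.13215.
\bibitem[HL]{HL} D. Hernandez, B. Leclerc, \emph{Cluster algebras and quantum affine algebras}, Duke Math. J. 154 (2010).
\bibitem[H]{H} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).
\bibitem[KKKO]{KKKO} S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. 31 (2018).
\bibitem[KK]{KK} M. Kashiwara, M. Kim, \emph{Laurent phenomenon and simple modules of quiver Hecke algebras}, Compos. Math. 155 (2019).
\bibitem[Kn]{Kn} A. Knapp, \emph{Representation theory of semisimple groups}, Princeton Univ. Press, 1986.
\bibitem[KV]{KV} A. Knapp, D. Vogan, \emph{Cohomological induction and unitary representations}, Princeton Univ. Press, 1995.
\bibitem[Knu]{Knu} D. Knuth, \emph{Overlapping Pfaffians}, Electron. J. Combin. 3 (1996).
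\bibitem[LMT]{LMT} E. Lapid, G. Mui\'c, M. Tadi\'c, \emph{On the generic unitary dual of quasisplit classical groups}, Int. Math. Res. Not. (2004).
\bibitem[Li1]{Li1} J.-S. Li, \emph{Singular unitary representations of classical groups}, Invent. Math. 97 (1989).
\bibitem[Li2]{Li2} J.-S. Li, \emph{On the classification of irreducible low rank unitary representations of classical groups}, Compos. Math. 71 (1989).
\bibitem[LPTZ]{LPTZ} J.-S. Li, A. Paul, E.-C. Tan, C.-B. Zhu, \emph{The explicit duality correspondence of $(Sp(p,q),O^*(2n))$}, J. Funct. Anal. 200 (2003).
\bibitem[Sa]{Sa} S. Sahi, \emph{Unitary representations on the Shilov boundary of a symmetric tube domain}, Contemp. Math. 145 (1993).
\bibitem[SR]{SR} S. Salamanca-Riba, \emph{On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case}, Duke Math. J. 96 (1999).
\bibitem[SV]{SV} B. Speh, D. Vogan, \emph{Reducibility of generalized principal series representations}, Acta Math. 145 (1980).
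\bibitem[T]{T} M. Tadi\'c, \emph{An external approach to unitary representations}, Bull. Amer. Math. Soc. 28 (1993).
\bibitem[V84]{V84} D. Vogan, \emph{Unitarizability of certain series of representations}, Ann. of Math. 120 (1984).
\bibitem[V86]{V86} D. Vogan, \emph{The unitary dual of $GL(n)$ over an archimedean field}, Invent. Math. 83 (1986).
\bibitem[WZ1]{WZ1} K. D. Wong, H. Zhang, \emph{The genuine unitary dual of complex spin groups}, arXiv:2303.10803.
\bibitem[WZ2]{WZ2} K. D. Wong, H. Zhang, \emph{The unitary dual of $U(n,2)$}, arXiv:2401.15660.
\end{thebibliography}

\end{document}
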